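# Tracy–Widom universality for last passage percolation beyond the exponent 3/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** Last passage percolation with general i.i.d. weights on an $n\times n^a$ rectangle is known to have Tracy–Widom fluctuations for $a<3/7$. Bodineau and Martin predicted in 2005 that $3/7$ is not a real threshold. We confirm this by proving the Tracy–Widom limit for every $a<9/13$. The centering acquires two terms that depend on the weight distribution, and we identify both.

## 1. Introduction

Attach i.i.d. copies of a random variable $\omega$ to the sites of $\mathbb Z^2$. Let $T(n,k)$ be the largest total weight of an up-right path from $(1,1)$ to $(n,k)$. All such paths have the same length, so we normalize $\mathbb E\omega=0$ and $\mathbb E\omega^2=1$.

**Previous results.** For exponential and geometric weights, Johansson [J] proved that $T$ has GUE Tracy–Widom fluctuations. The same is conjectured for general light-tailed weights, but it is known only in thin rectangles. Following Glynn and Whitt [GW], Baik and Suidan [BS1] and Bodineau and Martin [BM] proved that
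$$\frac{T(n,k)-2\sqrt{nk}}{n^{1/2}k^{-1/6}}\Rightarrow F_{\rm TW},\qquad k=\lfloor n^a\rfloor ,$$
for small $a$. The best range is $a<3/7$, for weights with all moments finite [BM]. McKeown and Zhang [MZ] obtained the directed landscape limit in the same range.

At $a=3/7$ the error of the Brownian coupling, which is about $k$, reaches the size of the fluctuations. Bodineau and Martin [BM, §3.1] raised the problem of passing this exponent, and gave a heuristic suggesting that one could reach $3/4$.

**Theorem.** *Suppose that $\mathbb Ee^{\lambda\omega}<\infty$ for small $|\lambda|$, and that the law of $\omega$ is lattice or has a nonzero absolutely continuous component. Let $\kappa_3,\kappa_4$ be its cumulants, let $\beta,\theta$ be the constants (1) and (2) below, and put*
$$c_1=\frac{\kappa_3}2-\beta,\qquad c_2=1-\theta+\frac{\kappa_4}6-\frac{\kappa_3^2}4 .$$
*Fix $a<9/13$. If $k=k(n)\to\infty$ and $k\le n^a$, then*
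$$\frac{T(n,k)-2\sqrt{nk}-c_1k-c_2k^{3/2}n^{-1/2}}{n^{1/2}k^{-1/6}}\Rightarrow F_{\rm TW}.$$

This covers Gaussian, uniform, Bernoulli and Poisson weights, for example. A nonzero $c_1$ term exceeds the fluctuations when $k\gg n^{3/7}$, and a nonzero $c_2$ term does so when $k\gg n^{3/5}$. We do not reach the heuristic exponent $3/4$, and the range $9/13\le a\le1$ remains open.

**Method.** We start from the strategy that Baik and Suidan [BS2] used for nonintersecting walks: couple the walks to Brownian motions by the Komlós–Major–Tusnády (KMT) theorem, then use an exact determinant. Here the coupling is too coarse to compare passage times. We use it instead to show that, over short times, the rows split into independent blocks of bounded size in which collisions are rare.

Within a block we compare the dynamics with a determinantal evolution to high order. A shift in height ($\beta$) and a shear in time ($\theta$) cancel the two leading effects of collisions. The remaining errors add up to about $k^2/n$, which is below the fluctuations when $a<9/13$.

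The constant $\beta$ comes from Siegmund's corrected diffusion approximation [Si]. The interpolation is a Lindeberg scheme with perturbed test functions; Suidan [Su] applied Lindeberg's method to thinner rectangles. The determinant is Warren's [W], its integration over interlacing patterns follows Sasamoto [Sa], and the comparison model is a Pólya ensemble in the sense of [FKK].

**Conventions.** Put $\ell=(\log n)^2$, and write $\tilde O(x)$ for $O(\ell^Cx)$. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability. Constants may depend on the law of $\omega$ and on $a$. Vectors carry the sup norm, and $n$ is large throughout.

## 2. The constants

Let $\omega,\omega'$ be independent weights and $\xi=\omega-\omega'$. Let $\mathbb S$ be the group generated by the support of $\xi$ in the lattice case, and $\mathbb S=\mathbb R$ otherwise. Let $S_t$ be the random walk from $0$ with steps distributed as $\xi$. Put $\tau_-=\min\{t\ge1:S_t\le0\}$ and $H=-S_{\tau_-}$, and define
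$$Qf(u)=\mathbb Ef(u^++\xi),\qquad \pi(f)=\mathbb E\sum_{t=1}^{\tau_-}f(S_t).$$
Let $\mathcal C$ be the class of locally bounded measurable functions on $\mathbb S$ that decay exponentially at $+\infty$ and grow at most polynomially at $-\infty$.

We use the key renewal theorem in the following form ([As, §VII.2], [St]). Suppose an interarrival law has an exponential moment, and is lattice or has an absolutely continuous component. If the forcing term is $O(e^{-cu})$, then the solution of the renewal equation converges exponentially fast (along the lattice in the lattice case).

**Lemma 1.** *If $f\in\mathcal C$ and $\pi(f)=0$, then $(Q-I)\chi=f$ has a solution $\chi\in\mathcal C$.*

*Proof.* By duality, $\mathbb E\sum_{0\le t<\tau_-}\delta_{S_t}$ is the renewal measure of the strict ascending ladder heights. It therefore gives bounded mass to unit intervals. Hence $H$ has exponential tails, $\pi$ is finite on $\mathcal C$, and for $u>0$
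$$\tilde f(u):=\mathbb E\sum_{0\le t<\tau_-}f(u+S_t)+\mathbb E[f(u-H);H\ge u]=O(e^{-cu}).$$

Let $F(u)$ be the expected sum of $f$ along the walk started at $u$, up to and including its first visit to $(-\infty,0]$, with time $0$ counted. Then $F=f+QF$. For $u>0$ this is the Markov property, and for $u\le0$ we have $F(u)=f(u)$ and $QF(u)=\pi(f)=0$.

For $u>0$ we also have $F(u)=\tilde f(u)+\mathbb E[F(u-H);H<u]$. The law of $H$ dominates the restriction of the law of $\xi$ to $[0,\infty)$, so the renewal theorem applies on $\mathbb S$. Take $\chi=F(\infty)-F$. ∎

Define
$$\beta=\frac{\mathbb EH^2}{2\mathbb EH},\qquad f_0(u)=\int_u^{u^+}(y+\beta)\,dy. \tag{1}$$
Then $\pi(f_0)=\mathbb Ef_0(-H)=0$. Let $\chi_0$ be the solution of $(Q-I)\chi_0=f_0$ constructed above. The function $\psi(u)=\mathbb E[\omega'\chi_0(u^++\omega-\omega')]$ lies in $\mathcal C$. Define
$$\theta=\beta^2-\frac{\mathbb EH^3}{3\mathbb EH}+\frac{2\pi(\psi)}{\mathbb EH},\qquad f_1(u)=\frac12\int_u^{u^+}\big((y+\beta)^2+\theta\big)\,dy. \tag{2}$$
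This value of $\theta$ makes $\pi(f_1)=\pi(\psi)$. So there is $\chi_1\in\mathcal C$ with $(Q-I)\chi_1=f_1-\psi$.

As a check, centered exponential weights give $H\sim{\rm Exp}(1)$, $\chi_0=-f_0$ and $\pi(\psi)=1$. Thus $\beta=\theta=1$ and $c_1=c_2=0$, in agreement with [J]. For Gaussian weights, the classical value of $\beta$ [Si] gives $c_1=\zeta(1/2)/\sqrt\pi\approx-0.824$.

## 3. Consequences of the Brownian coupling

Put $m=n/k$ and $D=n^{1/2}k^{-1/6}=m^{1/2}k^{1/3}$. Since $a<9/13$, we can fix $\eta\in(0,10^{-3})$ so that $K=\lceil n^\eta\rceil$ satisfies
$$K^{30}\big(\sqrt k+k^2/n\big)\le D. \tag{3}$$
Note that $m\ge K^{300}$. We use the scales
$$g=\lfloor\sqrt m/K^2\rfloor,\qquad \gamma=g/K,\qquad \sigma=(g/K^2)^2,\qquad s\sim(g/K^4)^2,\qquad \sigma_0=Kk.$$
Here $s$ is a multiple of $2b$, where $b$ is an integer constant fixed in Section 4.

Relabel the site $(x,y)$ as $(t,i)=(x+y-2,y)$, and call $t$ the time and $i\in\{1,\dots,k\}$ the row. A path steps from $(t,i)$ to $(t+1,i)$ or, by an *up-step*, to $(t+1,i+1)$. Extend the weights to all $t\in\mathbb Z$; only times $|t|\le2n$ will be used.

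Let $L(t,j;t',i)$ be the maximal weight of a path from $(t,j)$ to $(t',i)$, not counting its first site. It is $-\infty$ if there is no such path. With $t_*=n+k-2$, we have $T(n,k)=\omega(0,1)+L(0,1;t_*,k)$.

**Lemma 2.** *(i) W.o.p. all weights are at most $\ell$ in absolute value, and for all $t,j$ and $0\le r\le\tau$,*
$$\big|L(t,j;t+\tau,j+r)-2\sqrt{\tau r}\big|\le C\ell(\sqrt\tau+r). \tag{4}$$
*(ii) Fix $t,j$ and $1\le r\le\tau$. On an extended probability space there are i.i.d. ${\rm Exp}(1)$ variables $E_i$ such that w.o.p., for $j<i\le j+r$,*
$$L(t,j;t+\tau,i)-L(t,j;t+\tau,i-1)\ge\ell^{-1}\sqrt{\tau/r}\,E_i-Cr^2\ell. \tag{5}$$

*Proof.* By [KMT] we can couple each row, indexed by its original columns, to its own Brownian motion. W.o.p. the coupling errors, the weights and the Brownian oscillations over unit intervals are all at most $\ell$. As in [BM], rounding jump times shows that $L(t,j;t+\tau,j+r)$ is within $C(r+1)\ell$ of the Brownian last passage time across $r+1$ lines with duration $\tau-r$.

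By [Ba], the Brownian passage times of duration $1$ across $1,2,\dots$ lines are jointly distributed as the largest eigenvalues $\lambda^{(1)},\lambda^{(2)},\dots$ of the principal minors of a GUE matrix $M$ with entries of variance $1$. Also $\mathbb E\lambda^{(r+1)}=2\sqrt r+O(1)$ [LR]. Gaussian concentration gives (4).

For (ii), changing all the Brownian durations to $\tau$ costs $O(r^2\ell)$. The eigenvalue equation of a bordered matrix gives
$$\lambda^{(p)}-M_{pp}\ge\frac{E_p}{\lambda^{(p)}-\lambda^{(p-1)}},$$
where $E_p$ is the squared modulus of the component of the new column along the top eigenvector of the previous minor. These variables are i.i.d. ${\rm Exp}(1)$. For $p\le r+1$ the left side is at most $\ell\sqrt r$ w.o.p., and (5) follows. ∎

We use (5) through path crossing. Let $x_i(\cdot)$ be passage times from any initial data. If a maximizing path for $x_{i-1}(t+\tau)$ is in a row $\ge j$ at time $t$, then
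$$x_i(t+\tau)-x_{i-1}(t+\tau)\ge L(t,j;t+\tau,i)-L(t,j;t+\tau,i-1). \tag{6}$$
Indeed, that path meets the best path from $(t,j)$ to $(t+\tau,i)$, and we can exchange their final portions.

Until the last step of the proof we replace the single starting point by one source in each row. Put $\theta_i=\lfloor\theta(i-1)\rfloor$. Choose $g_j=gj+O(1)$ with $g_j\in\theta_j\omega_0+\mathbb S$, where $\omega_0$ is a fixed point of the support of $\omega$. Define
$$x_i(t)=\max_{j\le i}\big(g_j+L(\theta_j,j;t,i)\big),\qquad \Delta_i=x_i-x_{i-1}.$$
The *gaps* $\Delta_i$ lie in $\mathbb S$ whenever they are finite. With $x_0=-\infty$, for $t\ge\theta_i$ we have
$$x_i(t+1)=\max(x_i(t),x_{i-1}(t))+\omega(t+1,i). \tag{7}$$
Call a path *flat* if it makes fewer than $K$ up-steps in every time interval of length $g^2$. Put $N=\lceil30/\eta\rceil$.

**Lemma 3.** *There is an event $\mathcal G$ of probability at least $1-n^{-5}$ on which the conclusions of Lemma 2(i) hold, together with the following.*

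*(a) For $t\ge\theta_i$, every maximizing path for $x_i(t)$ is flat.*

*(b) For $t\ge\theta_i+2g^2$ we have $\Delta_i(t)\ge-K^3$ and $\max_{0\le p<N}\Delta_{i+p}(t)\ge\gamma$, whenever these gaps exist.*

*(c) For $\theta_i+3g^2\le t\le t'\le t+g^2$ we have $|x_i(t')-x_i(t)|\le K\sqrt{t'-t}+2K^4$.*

*Proof.* (a) Suppose a maximizing path has duration $\tau$ and $r\ge K$ up-steps. Comparing it with the horizontal path from source $i$ gives $gr\le2\sqrt{\tau r}+C\ell(\sqrt\tau+r)$. Hence $\tau/r\ge g^2/16$.

Now take any optimal path with $r\ge K$ up-steps and $v:=\tau/r\ge cg^2$. Consider a subpath with duration $\tau'$ and $r'\ge rK^{-1/3}$ up-steps. Apply (4) to the whole path and to its three pieces, and apply Cauchy–Schwarz to the two outer pieces. This gives
$$2\sqrt{\tau'r'}\ge2\sqrt{\tau r}-2\sqrt{\tau(r-r')}-C\ell(\sqrt{vr}+r)\ge\tfrac12r'\sqrt v .$$
So $\tau'/r'\ge v/16$. Any subpath with exactly $K$ up-steps is reached after $O(1/\eta)$ such reductions. Its duration is therefore at least $c'Kg^2>g^2$.

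(b) By (a), the relevant maximizing paths start before time $t-g^2$. At that time they are in rows at least $j=\max(1,i-1-K)$. Apply (5) and (6) with $\tau=g^2$ and $r\le2K$. The first claim holds w.o.p. The second fails with probability at most $(C\ell K^{-1/2})^N\le n^{-10}$, up to a negligible term. Take a union bound over $i$ and $t$.

(c) The horizontal path gives the lower bound. By (a), $x_i(t')=x_j(t)+L(t,j;t',i)$ for some $j\in[i-K,i]$. By (b), $x_j(t)\le x_i(t)+K^4$. Now use (4). ∎

## 4. A solvable comparison ensemble

We need a determinantal model with prescribed $\kappa_3$ and $\kappa_4$, of any signs. Put $\delta=1/200$ and
$$p(z)=1+\frac{b\delta}2z^2+\frac{b\kappa_3}6z^3+\Big(\frac{b^2\delta^2}8+\frac{b\kappa_4}{24}\Big)z^4 .$$
As $b\to\infty$, $p(w/\sqrt{b\delta})$ tends to $1+w^2/2+w^4/8$, whose zeros satisfy $|\operatorname{Im}w|>1.55$. Fix an integer $b$ so large that $p$ has degree four, its zeros satisfy $|\operatorname{Im}z|\ge21/\sqrt b$, and $|p(z)|\le e^{b\delta|z|^2}$ on $\mathbb C$.

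Let $\nu$ be the function with $\int e^{zx}\nu(x)\,dx=p(z)e^{(1-\delta)bz^2/2}$. Its moments up to order four equal those of a sum of $b$ weights. For $\tau=Jb\in[0,2n]$ with $J$ an integer, let $q=q_\tau$ be the convolution of $\nu^{*J}$ with the $N(0,\sigma_0)$ density. Its Laplace transform is
$$e^{\Theta(z)}=p(z)^Je^{Uz^2/2},\qquad U=(1-\delta)\tau+\sigma_0 .$$

**Lemma 4.** *The function $\nu$ is a probability density. The determinant $\det[q^{(j-1)}(\lambda_i)]_{i,j\le k}$ does not vanish on $\{\lambda_1>\dots>\lambda_k\}$.*

*Proof.* Let $\mathcal N$ be standard normal. By Laplace inversion,
$$q(U\zeta)=(2\pi U)^{-1/2}e^{-U\zeta^2/2}R(\zeta),\qquad R(\zeta)=\mathbb E\big[p(\zeta+\mathrm i\mathcal N/\sqrt U)^J\big].$$

The Grace–Walsh–Szegő theorem says that a symmetric multi-affine polynomial of full degree, evaluated at points of a circular region, takes the same value at some diagonal point of that region. Apply it to $R(\zeta)$ as a function of the $4J$ zeros of $p^J$. On the diagonal we get the Hermite polynomial $\mathbb E(x+\mathrm i\mathcal N)^{4J}$, whose zeros satisfy $|x|\le2\sqrt{4J}$. So every zero of $R$ lies within $2\sqrt{4J/U}\le6/\sqrt b$ of a zero of $p$.

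The zeros of $R$ therefore satisfy $|\operatorname{Im}\zeta|\ge15/\sqrt b$. The same argument with $J=1$ and $U=(1-\delta)b$ shows that $\nu$ has no real zero. Since $\int\nu=1$, it is positive.

Let $\mathcal T_r=\det[q^{(i+j)}]_{0\le i,j<r}$, with $\mathcal T_0=1$, and put
$$A_r(\zeta)=-\frac Ur(\log\mathcal T_r)''(U\zeta).$$
With $\rho=2/\sqrt b$, the location of the zeros gives
$$|A_1-1|=|(\log R)''|/U\le8/121\qquad\text{on }|\operatorname{Im}\zeta|\le2\rho .$$
Jacobi's identity $\mathcal T_{r+1}\mathcal T_{r-1}=\mathcal T_r\mathcal T_r''-(\mathcal T_r')^2$ yields
$$\frac{\mathcal T_{r+1}\mathcal T_{r-1}}{\mathcal T_r^2}(U\zeta)=-\frac{rA_r(\zeta)}U,\qquad A_r=A_1-\frac1{rU}\sum_{j=1}^{r-1}(r-j)(\log A_j)'' . \tag{8}$$

Put $\rho_r=\rho(2-\sqrt{r/k})$. We show by induction on $r\le k$ that $\mathcal T_r(U\zeta)\ne0$ and $|A_r-1|\le1/2$ on $|\operatorname{Im}\zeta|\le\rho_r$. Nonvanishing follows from the first formula in (8) at index $r-1$. For $j<r$ we have $|\log A_j|\le1$ on its strip, and $\rho_j-\rho_r\ge\rho(r-j)/(2\sqrt{rk})$. Cauchy's estimate gives
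$$|A_r-A_1|\le\frac{8k}{\rho^2U}\sum_{j<r}\frac1{r-j}=O\Big(\frac{\log n}K\Big),$$
which completes the induction.

So the Wronskians $\mathcal T_1,\dots,\mathcal T_k$ have no real zeros. By the generalized Rolle theorem, a nontrivial linear combination of $q,\dots,q^{(k-1)}$ has at most $k-1$ real zeros. This is the second claim. ∎

Consider interlacing patterns $(\lambda^r_i)_{i\le r\le k}$, meaning that $\lambda^{r+1}_{i+1}\le\lambda^r_i\le\lambda_i^{r+1}$. Give them the density $\det[q^{(j-1)}(\lambda^k_i)]$.

Integrating out level $k$ gives the same density with $k-1$ in place of $k$. To see this, take cumulative sums of the integrated rows; the last row becomes $(1,0,\dots,0)$. Hence the total mass is $1$, and by Lemma 4 the density is nonnegative. Let
$$Z^\tau_i=\lambda_1^{k+1-i},\qquad\text{so that }Z^\tau_1\ge\dots\ge Z^\tau_k .$$
We take these vectors independent of everything else. For $\tau=0$ the pattern is the GUE minor process with variance $\sigma_0$ [Ba].

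Inversion along $\operatorname{Re}z=\pm1$ gives $|q^{(j)}(\lambda)|\le n^{Cn}e^{-|\lambda|}$ for $j\le k$. Consequently
$$\mathbb E\big[(n+|Z^\tau|)^{Ck^2};\,|Z^\tau|>n^3\big]\ \text{ is negligible.} \tag{9}$$

Let $\Phi$ be the $N(0,\sigma)$ distribution function. Negative derivatives denote iterated integrals from $-\infty$. For an interval $B$ of rows and $y,z\in\mathbb R^B$, put
$$G_B(y,z)=\det\big[\Phi^{(j-i)}(z_j-y_i)\big]_{i,j\in B},\qquad G^\nu_B(y,z)=\mathbb E\,G_B(y+\Xi,z),$$
where the $\Xi_i$ are i.i.d. with density $\nu^{*s/b}$. We omit $B$ when $B=\{1,\dots,k\}$.

**Lemma 5.** *For all $y\in\mathbb R^k$ and $h\in\mathbb R$, we have $\mathbb E\,G(y,h-Z^{\tau+s})=\mathbb E\,G^\nu(y,h-Z^\tau)$.*

*Proof.* With $\varphi_i(u)=\Phi^{(1-i)}(u-y_i)$, we have $G(y,h-Z)=\det[\varphi_i^{(j-1)}(h-Z_j)]$. Integrate $Z_k,Z_{k-1},\dots,Z_2$ in this order, with $Z_j$ running from $\lambda_2^{k+2-j}$ to $Z_{j-1}$. Each upper limit contributes a multiple of the preceding column and drops out. Columns $2,\dots,k$ then have the original form for the remaining, smaller pattern.

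Iterating, the integral over all patterns with top level $\lambda$ is $\det[\varphi_i(h-\lambda_j)]$. Andréief's identity now gives
$$\mathbb E\,G(y,h-Z^\tau)=\det\big[(\Phi*q_\tau)^{(j-i)}(h-y_i)\big].$$
Averaging over $\Xi$, row by row, replaces $q_\tau$ by $q_{\tau+s}$. ∎

**Lemma 6.** *Suppose $V:=\tau+\sigma_0\sim n$. There is a number*
$$e=2\sqrt{Vk}+\frac{\kappa_3}2k+\Big(\frac{\kappa_4}6-\frac{\kappa_3^2}4\Big)\frac{k^{3/2}}{\sqrt V}+O(Kk^2/n)$$
*such that $(Z_1^\tau-e)/D\Rightarrow F_{\rm TW}$. Moreover, w.o.p. $Z_i^\tau\le e-ci\sqrt m+\ell D$ for all $i$.*

*Proof.* Let $k/2\le r\le k$. Level $r$ has density proportional to a Vandermonde determinant times $\det[q^{(j-1)}(\lambda_i)]$. The functions $(-\partial)^jq$ are biorthogonal to the polynomials $[w^j]e^{xw-\Theta(w)}$. Summing over $j<r$, level $r$ is determinantal with kernel
$$\mathcal K(x,y)=\frac1{(2\pi\mathrm i)^2}\oint dw\int dz\ \frac{z^re^{\Theta(z)-yz}}{w^re^{\Theta(w)-xw}}\,\frac1{z-w}.$$
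Here $w$ runs over a small loop around $0$, and $z$ over a vertical line to its right.

Near $0$, $\Theta(z)=Vz^2/2+\tau\big(\kappa_3z^3/6+\kappa_4z^4/24+O(z^5)\big)$. Let $e_r$ be the local minimum of $\Theta'(z)+r/z$, attained at $z_*\sim\sqrt{r/V}$. Expanding gives the stated formula for $e=e_k$. Also $de_r/dr=1/z_*\ge c\sqrt m$.

The function $f(z)=\Theta(z)+r\log z-e_rz$ has a double critical point at $z_*$. Uniformly in $r$ and locally uniformly in $\zeta$,
$$f_n(\zeta):=\frac{f(z_*\zeta)-f(z_*)}r\longrightarrow f_\infty(\zeta)=\frac{\zeta^2}2+\log\zeta-2\zeta+\frac32,\qquad f_\infty'(\zeta)=\frac{(\zeta-1)^2}\zeta .$$

For $z/z_*$ use the rays $1+te^{\pm\mathrm i\pi/3}$, $t\ge0$. Along them $\operatorname{Re}f_\infty$ strictly decreases. For large $t$, the bound $|p(z)|\le e^{b\delta|z|^2}$ gives $\operatorname{Re}f_n\le-t^2/8$, and it also justifies the deformation.

For $w/z_*$ use the segments $1+te^{\pm2\mathrm i\pi/3}$, $0\le t\le1$, joined by the arc of the unit circle through $-1$. Along this contour $\operatorname{Re}f_\infty$ strictly increases from $1$ to $-1$. Shift the first contour right, and the second left, by $r^{-1/3}$.

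Taylor expansion near $1$, and the convergence of $f_n$ elsewhere, give
$$\pm r\operatorname{Re}f_n(\zeta)\le C-cr\min(|\zeta-1|^3,|\zeta-1|^2),$$
with the upper sign on the first contour and the lower sign on the second. Substitute $x=e_r+ur^{1/3}/z_*$ and $y=e_r+u'r^{1/3}/z_*$, and conjugate by $e^{z_*(y-x)}$. By dominated convergence, the rescaled kernel tends to the Airy kernel. It is bounded by $Ce^{-u-u'}$ when $u,u'$ are bounded below.

Hadamard's inequality gives convergence of the Fredholm determinants, which proves the first claim. Integrating the diagonal of the kernel gives $\lambda_1^r\le e_r+\ell D/2$ w.o.p. The second claim follows from $Z_i\le Z_{\lceil i/2\rceil}$ and the bound on $de_r/dr$. ∎

## 5. Local structure of the determinant

In this section $y^\circ$ and $z$ are nondecreasing vectors of norm at most $n^4$. The argument $y$ need not be ordered. Put $\varrho=K^{-1/2}\sqrt\sigma\sim K^{3/2}\sqrt s$.

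**Lemma 7.** *Let $|B|\le N$, $W=G_B(\cdot,z)$ and $w=1-W(y^\circ)+n^{-100}$. Then $W(y^\circ)\in[0,1]$. For $|y-y^\circ|\le\varrho$ and multi-indices with $1\le|\mu|\le5$,*
$$|W(y)|\le1-w/2+2n^{-100},\qquad|\partial^\mu W(y)|\le w\,s^{-|\mu|/2}. \tag{10}$$
*If $\max_i(y_i^\circ-z_i)\le-\gamma$, then $w\le2n^{-100}$.*

*Proof.* Let $X$ be a system of Brownian motions indexed by $B$, each reflected upwards off the previous one. Its transition density over time $\sigma$ is $\det[\Phi^{(j-i+1)}(z_j-y_i)]$ [W, §4]. Integrating the columns from last to first gives $W(y)=\mathbb P_y(X(\sigma)\le z)$ for ordered $y$. This proves the first claim. It also proves the last, since $\gamma=K\sqrt\sigma$.

The system is monotone in its starting point. Shifting every starting coordinate by $\pm\varrho$ has the same effect on $X(\sigma)$ as adding the drift $\pm\varrho/\sigma$ to every driving motion. The corresponding Cameron–Martin density is $1+O(\ell K^{-1/2})$ w.o.p. Applying this to the complement of $\{X(\sigma)\le z\}$ gives
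$$|W(y)-W(y^\circ)|\le C\ell K^{-1/2}w\qquad\text{for ordered $y$ with }|y-y^\circ|\le\varrho. \tag{11}$$

In units of $\sqrt\sigma$, the derivatives of $W$ of order $M$ are at most $C_Mn^C$, with $C$ independent of $M$. So on this box $W$ agrees with a Taylor polynomial of large fixed degree up to an error $n^{-200}$. The same holds for their first five derivatives in units of $\varrho$.

The set in (11) contains $y^\circ+\varrho\{v\text{ ordered}:|v|\le1\}$, which is a rescaled copy of a fixed set with nonempty interior. All norms on polynomials of fixed degree are equivalent. Hence, on the whole box, $|W-W(y^\circ)|$ and $\varrho^{|\mu|}|\partial^\mu W|$ are $O(\ell K^{-1/2}w)$. This implies (10). ∎

W.o.p. $|\Xi|\le\ell\sqrt s$, and $W$ grows polynomially. Therefore
$$|G_B^\nu(y,z)|\le1-w/2+3n^{-100}\qquad\text{for }|y-y^\circ|\le\varrho/2. \tag{12}$$

**Lemma 8.** *Partition $\{1,\dots,k\}$ into intervals (blocks) of size at most $N$. Suppose that $y^\circ$ increases by at least $\gamma/2$ across each boundary between blocks, and let $|y-y^\circ|\le\varrho/2$.*

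*(i) The difference $G(y,z)-\prod_BG_B(y,z)$ is negligible.*

*(ii) If $y_i^\circ-z_i\ge\gamma$ for some $i\in B$, then $G_B(y,z)$ is negligible.*

*Both statements also hold for $G^\nu$.*

*Proof.* Measure lengths in units of $\sqrt\sigma$, which does not change the determinants. For $|u|\le Cn^4$ and $|d|<k$,
$$|\Phi^{(d)}(u)|\le n^{C(1+|d|)}\times\begin{cases}e^{-|u|},&d>0,\\ e^{-u^-},&d\le0.\end{cases} \tag{13}$$
For $d>0$ this follows from Cramér's bound $|\Phi^{(d)}(u)|\le C\sqrt{d!}\,e^{-u^2/4}$. For $d\le0$ it follows from $\Phi^{(d)}(u)=\mathbb E[(u-\mathcal N)^{|d|};\mathcal N\le u]/|d|!$. The entries of $G^\nu$ also obey (13), because $\mathbb Ee^{|\Xi_i|/\sqrt\sigma}\le C$. So one proof covers both cases.

(ii) Every permutation of $B$ uses an entry with row $\ge i$ and column $\le i$. The argument of that entry is at most $-K/2$. Apply (13).

(i) View a permutation as a set of arcs $i\to j$ from rows to columns. Call an arc *external* if it joins different blocks, and let its *span* be the number of block boundaries it crosses. Then $|j-i|\le2N\cdot\text{span}$. Give an external arc the cost $(z_j-y_i)^+$ if $j>i$, and $(y_i-z_j)^+$ if $j<i$. We claim that
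$$\text{total cost}\ \ge\ (K/6)\cdot\text{total span}. \tag{14}$$

Consider a boundary between rows $p$ and $p+1$. It is crossed by equally many upward and downward arcs, say $n_p$ of each. There is an interval $I_p$ of length $K/3$ separating $\{y_i:i\le p\}$ from $\{y_i:i>p\}$, and these intervals are disjoint.

Take $v\in I_p$. If $z_{p+1}>v$, every upward arc across this boundary has $y_i<v<z_j$. Otherwise, every downward arc across it has $z_j\le v<y_i$. Integrating over $v$ bounds the total cost below by $(K/3)\sum_pn_p$, which is (14).

Now group the permutations by their set $\mathcal X$ of external arcs. The empty set contributes $\prod_BG_B$. For any other $\mathcal X$, at most $2|\mathcal X|$ blocks are touched, and each contributes a minor of size at most $n^C$. The untouched blocks contribute a product of absolute value at most $2$, by (10) or (12). By (13) and (14), all nonempty $\mathcal X$ together contribute at most
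$$2\big((1+n^Ce^{-K/6})^{k^2}-1\big),$$
which is negligible. ∎

## 6. The comparison in one block

Let $\epsilon_i$ be independent symmetric variables with values $\pm\sqrt{\theta(i-1)-\theta_i}$, independent of the weights. They compensate for the rounding in $\theta_i$.

**Proposition 9.** *Let $B,y^\circ,z,W,w$ be as in Lemma 7, and put $W^\nu=G_B^\nu(\cdot,z)$. Run the recursion (7) on the rows of $B$ alone. Start it at time $0$ from a deterministic state with gaps in $\mathbb S$ and $|x_i(0)+\beta i-y_i^\circ|\le K^{5/4}\sqrt s$. Put*
$$Y_i(t)=x_i(t+d_i)+\beta i+\epsilon_i,\qquad d_i=\theta_i-\min_{j\in B}\theta_j .$$
*Let a hat denote multiplication by the indicator of $\{|y-y^\circ|\le\varrho/2\}$. Then*
$$\big|\mathbb E\,\widehat W(Y(3s/2))-\mathbb E\,\widehat{W^\nu}(Y(s/2))\big|\le Kws^{-3/2}.$$

*Proof.* By (4), w.o.p. $x_i(t)+\beta i$ stays within $O(K^{5/4}\sqrt s)=o(\varrho)$ of $y_i^\circ$ up to time $2s$. All averaging below is over displacements that are $\tilde O(\sqrt s)$ w.o.p. The functions involved grow polynomially, the weights have exponential tails, and $w\ge n^{-100}$. So, at negligible cost, we may drop the hats and use (10) at every point that occurs.

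Call a gap *close* if it is at most $\ell^2$. Apply (5) and (6) from the lowest row of $B$. At each time in $[s/2,2s]$, all gaps are at least $-C\ell$ w.o.p., and
$$\mathbb P(\text{some gap is close})=\tilde O(s^{-1/2}),\qquad\mathbb P(\text{at least two are close})=\tilde O(s^{-1}). \tag{15}$$

**Step 1: reduction.** Let $W_u$ be obtained from $W$ by adding an independent sum of $u$ weights to each coordinate and averaging. Differentiating row $i$ of $G_B$ gives minus row $i-1$, evaluated at $y_i$. The averaging is symmetric in the coordinates. So for $i-1,i\in B$,
$$\partial_iW_u\ \text{ is antisymmetric under }y_{i-1}\leftrightarrow y_i. \tag{16}$$
Replace the sums of $b$ weights by $\nu$-variables one at a time. Four moments match, so $W_s-W^\nu=O(s\cdot ws^{-5/2})$.

Let $\upsilon_i$ be independent variables, each distributed as $\epsilon_i$ plus a sum of $d_i$ weights. They are centered, and
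$$\operatorname{Var}\upsilon_i-\operatorname{Var}\upsilon_{i-1}=\theta .$$
Put $v_u(x)=\mathbb EW_u\big((x_i+\beta i+\upsilon_i)_i\big)$.

Compare $Y(t)$ with the vector obtained by omitting the maximum in (7) after time $t$. W.o.p. they differ by $O(\ell)$, and only in coordinates $i$ whose gap is close at time $t$. For those coordinates, (16) gives $\partial_iW_u=\tilde O(w/s)$ on the segment between the two vectors. By (15),
$$\mathbb EW_u(Y(t))=\mathbb Ev_u(x(t))+\tilde O(ws^{-3/2})\qquad(s/2\le t\le3s/2).$$
It remains to show that
$$\mathbb Ev_0(x(3s/2))-\mathbb Ev_s(x(s/2))=\tilde O(ws^{-3/2}). \tag{17}$$

**Step 2: expansion at a collision.** Define $\alpha_i(x)=\mathbb E\,\partial_i^2W_u(y)$, evaluated at
$$y_{i-1}=y_i=x_{i-1}+\beta(i-1),\qquad y_j=x_j+\beta j+\upsilon_j\quad(j\ne i-1,i).$$
This function does not depend on $x_i$. Put $\alpha_i'=\partial_{i-1}\alpha_i$. Then $\alpha_i=O(w/s)$ and $\alpha_i'=O(ws^{-3/2})$. Changing $u$ by one changes $\alpha_i$ and $\alpha_i'$ by $O(ws^{-2})$.

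Write $d=y_i-y_{i-1}$ and $\bar y=(y_i+y_{i-1})/2$. By (16),
$$\partial_iW_u(y)=d\,A(\bar y)+O(ws^{-2}|d|^3),$$
where $A(\bar y)$ is the value of $\partial_i^2W_u$ at $y_{i-1}=y_i=\bar y$. In the average defining $v_u$,
$$d=\Delta_i+\beta+\upsilon_i-\upsilon_{i-1},\qquad \bar y-x_{i-1}-\beta(i-1)=\tfrac12(\Delta_i+\beta+\upsilon_i+\upsilon_{i-1}).$$
Expand $A$ to first order and average. For $|\Delta_i|\le\ell^2$ this gives
$$\partial_iv_u(x)=\alpha_i\,(\Delta_i+\beta)+\tfrac12\alpha_i'\,\big((\Delta_i+\beta)^2+\theta\big)+\tilde O(ws^{-2}). \tag{18}$$

**Step 3: correctors.** Define
$$\Psi_u(x)=\sum_i\big(\alpha_i(x)\chi_0(\Delta_i)+\alpha_i'(x)\chi_1(\Delta_i)\big).$$
Let $x'$ be the state one step after $x$, and put $x_i^\vee=\max(x_i,x_{i-1})$. Then $\mathbb E_xv_{u-1}(x')=v_u(x^\vee)$. So the one-step drift of $v-\Psi$ is
$$\mathcal R=\big[v_u(x^\vee)-v_u(x)\big]-\big[\mathbb E_x\Psi_{u-1}(x')-\Psi_u(x)\big].$$
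Gaps that are not close contribute negligibly, because $\chi_0$ and $\chi_1$ decay exponentially. In particular, $\mathcal R$ is negligible if no gap is close.

*Exactly one close gap, $\Delta_i$.* Integrating (18) in $x_i$, the first bracket equals
$$\alpha_if_0(\Delta_i)+\alpha_i'f_1(\Delta_i)+\tilde O(ws^{-2}).$$
Write $\omega_j$ for the new weights. The new gap is $\Delta_i^++\omega_i-\omega_{i-1}$, and the new value of $\alpha_i$ is $\alpha_i+\sum_{j\ne i}\omega_j\partial_j\alpha_i+\tilde O(ws^{-2})$. The terms with $j\ne i-1$ are centered and independent of the new gap. So the second bracket equals
$$\alpha_i\,(Q-I)\chi_0(\Delta_i)+\alpha_i'\,\big(\psi+(Q-I)\chi_1\big)(\Delta_i)+\tilde O(ws^{-2}).$$
By the definitions of $\chi_0$ and $\chi_1$, the main terms cancel, and $\mathcal R=\tilde O(ws^{-2})$.

*At least two close gaps.* Move from $x$ to $x^\vee$ one coordinate at a time, from the top row down. Discarding all terms of size $\tilde O(ws^{-3/2})$ gives
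$$\mathcal R=\sum_{i\text{ close}}\alpha_i\big[f_0(\Delta_i)-\mathbb E_x\chi_0(x_i'-x_{i-1}')+\chi_0(\Delta_i)\big]+\tilde O(ws^{-3/2}).$$
If $\Delta_{i-1}$ is not close, or does not exist, then $\Delta_i$ moves according to $Q$ and the bracket vanishes.

If $\Delta_{i-1}$ is close, use (16) twice. On $\{y_{i-1}=y_i\}$ we have $\partial_i^2W_u=-\partial_i\partial_{i-1}W_u$, and the right side vanishes on $\{y_{i-2}=y_{i-1}\}$. Thus $\alpha_i=\tilde O(ws^{-3/2})$. In both cases $\mathcal R=\tilde O(ws^{-3/2})$.

By (15), $\mathbb E|\mathcal R|=\tilde O(ws^{-5/2})$ at each of the $s$ steps. At the two endpoints, $\mathbb E|\Psi|=\tilde O(ws^{-1}\cdot s^{-1/2})$. Summing proves (17). ∎

## 7. Interpolation

Return to the full system of Section 3, and put
$$Y_i(t)=x_i(t+\theta_i)+\beta i+\epsilon_i .$$
Let $t_1=t_*-\theta_k-\sigma_0$. Choose $t_0\in[4g^2,5g^2]$ so that $s$ divides $t_1-t_0$. For $t=t_0,t_0+s,\dots,t_1$ define
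$$M_t=\max_i\big(Y_i(t)+Z_i^{t_1-t}\big).$$
Let $e$ be the centering of Lemma 6 for $\tau=t_1-t_0$.

**Proposition 10.** *If $F$ is a distribution function with a smooth compactly supported density, then*
$$\mathbb EF\Big(\frac{M_{t_1}-e}D\Big)-\mathbb EF\Big(\frac{M_{t_0}-e}D\Big)\to0 .$$

*Proof.* **Blocks.** Fix $t$, and let $\mathcal F$ be generated by the weights $\omega(t',j)$ with $t'\le t+\theta_j-s$. Define $\tilde x_i$ like $x_i$, but using flat paths only. On $\mathcal G$ we have $\tilde x=x$ at all the times used below.

If a flat path passes through $(t'',j)$ and later through $(t',i)$, then $i-j\le K(1+(t'-t'')/g^2)$. This implies $t''-\theta_j\le t'-\theta_i+CK$. Hence $\tilde x_i(t')$ is $\mathcal F$-measurable for $t'\le t+\theta_i-2s$.

Put $p_i=\tilde x_i(t+\theta_i-2s)+\beta i$ and $y_i^\circ=\max_{j\le i}p_j$. Cut the rows into blocks wherever $y^\circ$ increases by at least $\gamma/2$. This partition is $\mathcal F$-measurable. On $\mathcal G$, Lemma 3(b),(c) gives:

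> $(\ast)$ The increments of $i\mapsto p_i$ are at least $-CK^4$, and among any $N$ consecutive increments one is at least $\gamma-CK^4$. The same holds for $i\mapsto Y_i(t)$.

So on $\mathcal G$ we have $y_i^\circ=p_i+O(K^4)$, and all blocks have size at most $N$. By Lemma 3(c), also
$$|x_i(t')+\beta i-y_i^\circ|\le CK\sqrt s\qquad\text{for }|t'-t-\theta_i|\le3s. \tag{19}$$

For a block $B$ put $t_B=t+\min_{j\in B}\theta_j$. Let $x^B$ solve (7) on the rows of $B$ alone, started at time $t_B-2s$ from $\tilde x(t_B-2s)$. Given $\mathcal F$, these chains are independent. From time $t_B-s/2$ on, each is driven by weights independent of $\mathcal F$.

On $\mathcal G$, (19) shows that the gap below each block stays positive, since $K\sqrt s=o(\gamma)$. Therefore $x^B=x$ on $B$ up to time $t_B+2s$.

**One step.** Fix a nondecreasing $z$ with $|z|\le n^4$. We claim that
$$\Big|\mathbb E\,\mathbf 1_{\mathcal G}\big[G(Y(t+s),z)-G^\nu(Y(t),z)\big]\Big|\le CKs^{-3/2}\,\mathbb P\big(|\max_i(y_i^\circ-z_i)|\le\gamma\big)+Cn^{-5}. \tag{20}$$

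Let $\mathcal G_0\in\mathcal F$ be the event that $|y^\circ|\le n^4$ and all blocks have size at most $N$. Let $E_B$ be the event that $x^B(t_B-s/2)$ satisfies the hypothesis of Proposition 9. Define $Y^B$ from $x^B$ as $Y$ is defined from $x$. On $\mathcal G$, Lemma 8(i) and (19) let us replace the two determinants by
$$\mathbf 1_{\mathcal G_0}\prod_B\mathbf 1_{E_B}\widehat{G_B}(Y^B(t+s),z)\qquad\text{and}\qquad\mathbf 1_{\mathcal G_0}\prod_B\mathbf 1_{E_B}\widehat{G_B^\nu}(Y^B(t),z).$$
These products are always bounded by $2$, so removing $\mathbf 1_{\mathcal G}$ costs $O(n^{-5})$.

On $\mathcal G_0$, their conditional expectations given $\mathcal F$ factor as $\prod_Ba_B$ and $\prod_Ba_B'$. By Proposition 9, (10) and (12),
$$|a_B-a_B'|\le Kw_Bs^{-3/2},\qquad|a_B|,|a_B'|\le1-w_B/2+3n^{-100}.$$
Telescoping gives
$$\Big|\prod_Ba_B-\prod_Ba_B'\Big|\le CKs^{-3/2}\Big(\sum_Bw_B\Big)e^{-\sum_Bw_B/2}\le CKs^{-3/2}.$$
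In particular, the bound does not grow with the number of blocks.

If $\max_i(y_i^\circ-z_i)<-\gamma$, then $\sum_Bw_B\le n^{-98}$ by Lemma 7. If $\max_i(y_i^\circ-z_i)>\gamma$, both products are negligible by Lemma 8(ii). This proves (20).

**Summation.** Define
$$I(t)=\int\frac1DF'\Big(\frac{h-e}D\Big)\,\mathbb E\big[\mathbf 1_{\mathcal G}\,G(Y(t),h-Z^{t_1-t})\big]\,dh .$$
By Lemma 5, $I(t)$ is unchanged if $G$ is replaced by $G^\nu$ and $Z^{t_1-t}$ by $Z=Z^{t_1-t-s}$. By (9), we may restrict to $|Z|\le n^3$.

Apply (20) with $z=h-Z$. For given $y^\circ$ and $Z$, the event in (20) confines $h$ to an interval of length $2\gamma$. Therefore
$$|I(t+s)-I(t)|\le CKs^{-3/2}\gamma/D+Cn^{-5}.$$
There are at most $2n/s$ steps. Since $\gamma\sim K^3\sqrt s$ and $s\sim mK^{-12}$, (3) gives
$$|I(t_1)-I(t_0)|\le\frac{CK^{28}k^2}{nD}+Cn^{-4}\to0 .$$

Finally, on $\mathcal G\cap\{|Z^{t_1-t}|\le n^3\}$, Lemmas 7 and 8 show that $G(Y(t),h-Z^{t_1-t})$ is bounded by $2$. They also show that it equals $\mathbf 1\{M_t\le h\}+o(1)$ unless $|h-M_t|\le2\gamma$. Since $\gamma=o(D)$, we get $I(t)=1-\mathbb EF((M_t-e)/D)+o(1)$. ∎

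## 8. Proof of the theorem

**The initial time.** Work on $\mathcal G$. By flatness, a maximizing path for $x_i(t_0+\theta_i)$ has at most $7K$ up-steps and duration at most $6g^2$. By (4),
$$Y_i(t_0)\le3gi+Kg\quad\text{for all }i,\qquad Y_1(t_0)\ge-Kg .$$
Note that $Kg=o(D)$, and write $Z=Z^{t_1-t_0}$.

For $i\le Kk^{1/3}$ we have $Z_i+3gi\le Z_1+3D/K$. For larger $i$, Lemma 6 gives $Z_i+3gi\le e-cKD$ w.o.p. Hence $M_{t_0}=Z_1+o_{\mathbb P}(D)$. By Lemma 6 and Proposition 10,
$$(M_{t_1}-e)/D\Rightarrow F_{\rm TW}. \tag{21}$$

**The final time.** Put $X=x_k(t_*)$ and $r_1=K^8(1+k/m)$. Since $Z^0$ comes from the GUE minor process, w.o.p.
$$M_{t_1}=\max_{0\le r<k}\big(Y_{k-r}(t_1)+2\sqrt{\sigma_0r}\big)+O(\ell\sqrt{\sigma_0}).$$
By $(\ast)$, $Y_k(t_1)-Y_{k-r}(t_1)\ge\gamma(r/(2N)-1)$. So the maximum is attained at some $r\le C(1+\sigma_0/\gamma^2)\le r_1$.

On the other hand,
$$X=\max_{0\le r<k}\big(x_{k-r}(t_*-\sigma_0)+L(t_*-\sigma_0,k-r;t_*,k)\big).$$
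By flatness, this maximum is attained at some $r\le K(1+\sigma_0/g^2)\le r_1$.

For $r\le r_1$, the times $t_1+\theta_{k-r}$ and $t_*-\sigma_0$ differ by $O(r_1)$. Applying Lemma 3(c) one step at a time gives
$$Y_{k-r}(t_1)=x_{k-r}(t_*-\sigma_0)+\beta k+O(K^4r_1).$$
Together with (4) and (3), this shows that with probability tending to one,
$$M_{t_1}=X+\beta k+O\big(K^4r_1+\ell\sqrt{\sigma_0}\big)=X+\beta k+o(D).$$

In Lemma 6 we have $V=t_*-\theta_k-t_0=n+(1-\theta)k+O(g^2)$. Hence
$$e-\beta k=2\sqrt{nk}+c_1k+c_2k^{3/2}n^{-1/2}+o(D).$$
By (21), the theorem holds with $X$ in place of $T(n,k)$.

**Removing the sources.** The whole argument applies unchanged to source values $g_j=2gj+O(1)$, with the same weights and scales. Call the resulting passage time $X'$. If $j_*$ is an optimal source for $X$, then
$$X'\ge X+gj_*-O(1).$$
After the same centering and scaling, $X$ and $X'$ have the same limit law, and they are ordered. Their difference is therefore $o_{\mathbb P}(D)$. So $gj_*=o_{\mathbb P}(D)$.

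Using source $1$ gives $T(n,k)\le X+O(\ell)$ on $\mathcal G$. For the reverse bound, take a maximizing path from source $j_*$, and let $t'=\lceil3+|\theta|\rceil(j_*+K)$. By flatness, the row of the path at time $t'$ is at most $2(j_*+K)\le t'$. That site can be reached from $(0,1)$. Replacing the initial portion of the path changes $O(j_*+K)$ weights, so
$$T(n,k)\ge X-g_{j_*}-C\ell(j_*+K)=X-o_{\mathbb P}(D).$$
Thus $T(n,k)=X+o_{\mathbb P}(D)$, and the theorem follows. ∎
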